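# An optimal bound for colouring graphs of bounded local density

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph of maximum degree $\Delta$ is $\sigma$-sparse if every neighbourhood spans at most $(1-\sigma)\binom\Delta2$ edges. For $0<\sigma\le0.0199$ and large $\Delta$, we determine the largest chromatic number of such a graph exactly. It equals the order of the largest clique that the condition permits, which is $\sqrt{1-\sigma}\,\Delta+O(1)$. For every $\sigma$ we prove the bound $(2/(2+\sigma)+o(1))\Delta$, even for list colouring. Both results improve a theorem of Hurley, de Joannis de Verclos and Kang. For large $\Delta$, our method also proves Reed's conjecture when the clique number is at least $0.98\Delta$, and the ordinary colouring form of Vu's conjecture when the codegree bound is at least $0.99\Delta$.

## 1 Introduction

We study the following extremal question.

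> *How many colours can a graph of maximum degree $\Delta$ need, if a prescribed proportion of the possible edges is absent from each neighbourhood?*

A graph $G$ is *$\sigma$-sparse* if every neighbourhood spans at most $(1-\sigma)\binom{\Delta(G)}2$ edges. For $\sigma=1$, Johansson [15] showed that $O(\Delta/\log\Delta)$ colours suffice. As $\sigma\to1$, the answer is known up to a constant factor [1, 10].

For fixed $\sigma$, one asks how large a saving $\varepsilon$ is possible in the bound $\chi\le(1-\varepsilon+o(1))\Delta$. Molloy and Reed [18] obtained $0.0238\sigma$, and Bruhn and Joos [5] obtained $0.1827\sigma-0.0778\sigma^{3/2}$. Bonamy, Perrett and Postle [3] reached $0.3012\sigma-0.1283\sigma^{3/2}$, also for the list chromatic number $\chi_\ell$. To our knowledge the best bound of this kind, and the one used in recent work such as [9], is the following.

**Theorem 1.1** (Hurley, de Joannis de Verclos and Kang [14]). *For $\iota>0$ and $0<\sigma\le1$, every $\sigma$-sparse graph $G$ of sufficiently large maximum degree $\Delta$ has $\chi(G)\le(1-\sigma/2+\sigma^{3/2}/6+\iota)\Delta$.*

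It was observed in [14] that cliques make the term $\sigma/2$ best possible as $\sigma\to0$. We prove that cliques are exactly extremal on a whole interval.

**Theorem 1.2.** *There is $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$ and $0<\sigma\le0.0199$. The largest chromatic number of a $\sigma$-sparse graph of maximum degree $\Delta$ is the least positive integer $q$ with $\binom q2>(1-\sigma)\binom\Delta2$. In particular, it lies between $\sqrt{1-\sigma}\,\Delta$ and $\sqrt{1-\sigma}\,\Delta+2$.*

Our second result covers every $\sigma$. It applies to list colouring, an extension left open in [14].

**Theorem 1.3.** *For each $\iota>0$ there is $\Delta_0$ such that, for $0<\sigma\le1$, every $\sigma$-sparse graph $G$ of maximum degree $\Delta\ge\Delta_0$ has*
$$\chi_\ell(G)\le\Big(\frac2{2+\sigma}+\iota\Big)\Delta .$$

This coefficient is smaller than that of Theorem 1.1 by $\sigma^{3/2}(1-\sqrt\sigma)(2-\sqrt\sigma)/(12+6\sigma)$, which is positive for all $0<\sigma<1$. For $\sigma$ close to $1$ the logarithmic bounds of [1, 10] remain stronger. In that regime cliques cease to be extremal, so Theorem 1.2 needs some restriction on $\sigma$.

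**Proposition 1.4.** *For $\sigma=0.994$ there are $\sigma$-sparse graphs of arbitrarily large maximum degree $\Delta$ with $\chi>0.08\Delta$, whereas $\sqrt{1-\sigma}<0.078$.*

*Proof.* By Bollobás [2], some $500$-regular triangle-free graph has independence ratio at most $2\ln(500)/500<0.0249$. Replace its vertices by copies of $K_m$ and its edges by complete joins. Then $\Delta=501m-1$ and $\chi>m/0.0249>0.08\Delta$. Each neighbourhood spans at most $1501m^2/2$ edges, which is less than $0.006\binom\Delta2$ for large $m$. ∎

Theorem 1.2 comes from a local criterion for colourability. Let $\chi_2(J)$ be the least number of colours in a proper colouring of $J$ that uses each colour at most twice.

**Theorem 1.5.** *There is $k_0$ such that the following holds for every integer $k\ge k_0$. If $k\ge0.99\Delta(G)$ and $\chi_2(G[N[v]])\le k$ for every vertex $v$, then $\chi(G)\le k$.*

The closest earlier result is due to Molloy and Reed [19]. They showed that $k$-colourability of all closed neighbourhoods suffices when $\Delta-k$ is at most about $\sqrt\Delta$. Restricting the class sizes allows $\Delta-k$ to be linear in $\Delta$.

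#### Structure of the paper

Subsections 1.1 and 1.2 state the consequences for the conjectures of Reed and Vu, and Subsection 1.3 collects our tools. Section 2 proves a theorem on independent transversals and deduces Theorem 1.3. Section 3 proves Theorem 1.5, and Section 4 derives the remaining results. We do not revisit the application in [14] to the strong chromatic index, since Cheng and Wang [7] have recently proved the Erdős–Nešetřil conjecture for large maximum degree.

### 1.1 A range of Reed's conjecture

Write $\omega$ for the clique number.

**Conjecture 1.6** (Reed [22]). *Every graph satisfies $\chi\le\lceil(\Delta+1+\omega)/2\rceil$.*

Reed proved this for large $\Delta$ when $\omega\ge(1-1/70000000)\Delta$. Recently Murff and Arsiwalla [20] proved $\chi\le\lceil\frac34(\Delta+1)+\frac14\omega\rceil$ for all graphs. We obtain the conjectured bound itself whenever $\omega\ge0.98\Delta$ and $\Delta$ is large.

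**Theorem 1.7.** *Every graph of sufficiently large maximum degree $\Delta$ satisfies $\chi\le\max\{\lceil0.99\Delta\rceil,\lfloor(\Delta+1+\omega)/2\rfloor\}$.*

### 1.2 A range of Vu's conjecture

**Conjecture 1.8** (Vu [25]). *Fix $\iota>0$ and $0<\hat\sigma<1$. If $\Delta$ is large and any two vertices have at most $(1-\hat\sigma)\Delta$ common neighbours, then $\chi_\ell\le(1-\hat\sigma+\iota)\Delta$.*

Special classes of graphs are treated in [8, 16], and the regime $\hat\sigma\to1$ in [4]. For ordinary colouring and small $\hat\sigma$, the saving obtained in [14] is $\hat\sigma/(1+2\hat\sigma)-(2\hat\sigma)^{3/2}$. We know of no earlier proof of the conjectured bound for general graphs at any fixed $0<\hat\sigma<1$, even for ordinary colouring. Part (a) below gives one for ordinary colouring when $\hat\sigma\le0.01$.

**Theorem 1.9.** *Fix $\iota>0$ and $0<\hat\sigma<1$. Let $G$ have sufficiently large maximum degree $\Delta$, and suppose that adjacent vertices have at most $\Lambda$ common neighbours.*

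*(a) We have $\chi(G)\le\max\{\lceil0.99\Delta\rceil,\Lambda+2\}$.*

*(b) If $\Lambda\le(1-\hat\sigma)\Delta$, then $\chi_\ell(G)\le\big(1-\frac{\hat\sigma}{1+2\hat\sigma}+\iota\big)\Delta$.*

### 1.3 Notation and preliminaries

We write $N(v)$ and $N[v]$ for open and closed neighbourhoods. An *antimatching* is a set of disjoint nonadjacent pairs. If $J$ has $n$ vertices and a largest antimatching of size $\nu$, then $\chi_2(J)=n-\nu$, and the $n-2\nu$ unmatched vertices form a clique.

We use Hall's theorem, the Tutte–Berge formula, Azuma's inequality, and the marking theorem and Mecke formula for Poisson processes. We also use the following results.

**The Lovász local lemma.** *Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d\ge1$ of the others. If $4pd\le1$, then with positive probability none occurs.*

**Theorem 1.10** (Haxell [12, 13]). *Let the vertices of a graph of maximum degree at most $d$ be partitioned into nonempty parts.*

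*(a) If all parts have size at least $2d$, then some independent set meets every part.*

*(b) If all parts have size $m\ge3d$, then some proper $m$-colouring uses each colour once on every part.*

**Theorem 1.11** (Erdős and Gallai [11]). *A graph with matching number $\nu$ and $n\ge(5\nu+3)/2$ vertices has at most $\binom n2-\binom{n-\nu}2$ edges.*

## 2 List colouring graphs of bounded local density

We express colouring problems as independent transversal problems in auxiliary graphs, whose vertices we call *nodes*. Asymptotic notation refers to an integer $D\to\infty$.

Let $F$ be a graph whose closed neighbourhoods have size at most $D$. Attach $D-|N_F[u]|$ new leaves to each node $u$ of $F$, and let $N^+[u]$ be the resulting closed neighbourhood, of size $D$. Order all nodes, including the new leaves, uniformly at random. Call $u\in V(F)$ a *leader* if it comes first in $N^+[u]$. Put
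$$\beta(x)=\mathbb P[N_F[x]\text{ contains a leader}],\qquad f(b,y)=\frac1{(1+y)(b+y)}.$$

**Theorem 2.1.** *Fix $C\ge1$ and $\iota>0$, and let $D$ be sufficiently large. Let $F$ be as above, and let $H\supseteq F$ have the same node set. For each node $x$, let $b_x\ge\max\{\beta(x),1/4\}$ and $0\le y_x\le C$ satisfy $|N_H(x)\setminus N_F(x)|\le y_xD$. Consider disjoint sets of nodes, called parts, each of size at most $CD$ and each meeting every component of $H$ in at most two nodes. If*
$$\sum_{x\in P}f(b_x,y_x)\ge(1+\iota)D$$
*for every part $P$, then some independent set of $H$ meets every part.*

The extra edges of $H$ will be needed only in Section 3.

#### Structure of the proof

In Subsection 2.1 we sample an independent set that contains, on average, at least one node of each part. Like the procedure of [14], it uses random priorities and gives unused colours further chances. Our estimate of $\beta$ avoids their inclusion–exclusion over triples.

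In Subsection 2.2 we turn this average into a transversal in a single pass. No common reservoir of colours is needed, which is why lists cause no difficulty. The analysis draws on the treatment of random greedy packing by Spencer [24] and by Rödl and Thoma [23], and on the query trees of Nguyen and Onak [21].

### 2.1 Sampling an independent set

**Lemma 2.2.** *Let $W=N_F[x]$ and $n=|W|$. For $u\in W$ let $s_u=|W\setminus N_F[u]|$, and put $M=\sum_{u\in W}s_u$. Then*
$$\beta(x)\le\frac nD-\frac1D\sum_{(u,w)}\frac1{2D-n+s_u+s_w}\le\frac{2n^2}{2nD+M},$$
*where the sum is over the $M$ ordered pairs of distinct nonadjacent nodes of $W$.*

*Proof.* Let $X$ count the leaders in $W$, so that $\mathbb EX=n/D$. For a pair $(u,w)$ in the sum, let $E_{uw}$ be the event that $u$ is first in $Z=W\cup N^+[u]\cup N^+[w]$ and $w$ is first in $N^+[w]$. Since $u\notin N^+[w]$, its probability is $1/(|Z|D)$. Moreover,
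$$|Z|\le n+(D-n+s_u)+(D-n+s_w).$$
If $E_{uw}$ occurs, then $u$ and $w$ are leaders and $u$ is the first node of $W$. So at most $X-\mathbf 1_{X\ge1}$ of these events occur. Taking expectations gives the first inequality.

For the second we may assume $M>0$. Let $(a_{uw})$ be the adjacency matrix of the complement of $F[W]$. We have de Caen's inequality [6] in the form
$$0\le\sum_{u,w\in W}\Big(a_{uw}-\frac{s_u}n-\frac{s_w}n+\frac M{n^2}\Big)^2=M-\frac2n\sum_us_u^2+\frac{M^2}{n^2}.$$
Thus the mean of $s_u+s_w$ over our pairs, which is $2\sum_u s_u^2/M$, is at most $n+M/n$. By convexity, the sum in the statement is at least $M/(2D+M/n)$. This gives the second inequality. ∎

Now take the setting of Theorem 2.1, and let $H^+$ be $H$ together with the new leaves. Until the end of Subsection 2.2, neighbourhoods and components refer to $H^+$ unless indicated. Choose an integer $R$ with $(1+\iota)(1-e^{-R/4})^2\ge1$. Put $T=R^2$, and divide $[0,T]$ into $R$ *periods* of length $R$.

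A *point* is a pair $(x,t)$ consisting of a node and a time. Given a finite set of points with distinct times, we use the following rule.

- A point $(x,t)$ is a *winner* if $x\in V(F)$ and no earlier point of the same period lies at a node of $N[x]$.
- A winner $(x,t)$ is *accepted* if no earlier winner lies at a node of $N[x]$.

The nodes of the accepted points form an independent set. The *past* of $(x,t)$ consists of the points reachable from it by one or more steps, each to an earlier point at the same or an adjacent node. Acceptance depends only on the past.

Let $a(x,t)$ be the probability that $(x,t)$ is accepted when it is added to a Poisson process of rate $1/D$ at every node. For a part $P$, put
$$g_P(t)=\frac1D\sum_{x\in P}\int_0^ta(x,s)\,ds .$$

**Lemma 2.3.** *Every part satisfies $g_P(T)\ge1$. In particular, $|P|\ge D/T$.*

*Proof.* By the Mecke formula, $g_P(T)$ is the expected number of accepted points at nodes of $P$.

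In a given period, $x$ carries a winner with probability at least $(1-e^{-R})/((1+y_x)D)$. Order the nodes by their first points after the start of the period, extending the process beyond $T$ for this purpose. This order is uniform, and winners lie at leaders. So the probability $p$ that $N[x]$ carries a winner in the period is at most $b_x+y_x$.

Periods are independent. Hence $x$ carries an accepted point with probability at least
$$\frac{1-e^{-R}}{(1+y_x)D}\sum_{j=0}^{R-1}(1-p)^j\ge\frac{1-e^{-R}}{(1+y_x)D}\cdot\frac{1-e^{-R/4}}{b_x+y_x}.$$
Now sum over $x\in P$. ∎

### 2.2 Rounding: proof of Theorem 2.1

Put $B=C+1$, so that parts and closed neighbourhoods have at most $BD$ nodes. Set
$$\rho=e^{-BT},\qquad\eta=\frac\rho{40BT},\qquad N_0=\lceil e^{2BT/\eta}/\eta\rceil,\qquad L=\lceil\sqrt D\rceil .$$
For each part choose $t_P$ with $g_P(t_P)=1-\eta$, and let $\mu_P(t)=1-g_P(\min\{t,t_P\})\ge\eta$.

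**The process.** Generate points, called *proposals*, by independent Poisson processes. The rate is $1/(D\mu_P(t))$ at each node of a part $P$, and $1/D$ at nodes in no part. Examine the proposals in order of time. A proposal is *live* unless it lies in a part that has already been served. A live proposal in $P$ *serves* $P$ if it precedes $t_P$ and is accepted by the rule applied to the live proposals.

The rates are chosen so that $P$ should be unserved at time $t$ with probability about $\mu_P(t)$. The live proposals should then have rate about $1/D$.

**Queries.** The outcome can be computed by two recursive procedures. To *scan* a set of nodes before time $t$ is to reveal its proposals before $t$.

- A *part query* $(P,t)$ scans $P$ before $\min\{t,t_P\}$ and makes a node query at each proposal found. It answers yes if one of these proposals would be accepted, given the live proposals in its past.
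- A *node query* $(x,t)$ first finds the past of $(x,t)$ among all proposals, by successively scanning closed neighbourhoods. For each point $(z,s)$ found with $z$ in a part $P'$, it then makes the part query $(P',s)$ to learn whether that point is live.

A part query correctly reports whether $P$ is served before $t$. Indeed, a proposal it finds that would be accepted either serves $P$ or comes after $P$ has been served. The *subject* of a part query is its part, and the subject of a node query is the component of its node.

In the *ideal* version of the recursion, every query uses its own independent copy of the proposal process.

**Claim 1.** *An ideal query, together with its descendants, finds more than $N_0$ points with probability at most $\eta$. An ideal query $(P,t)$ answers no with probability $\mu_P(t)$. An ideal query $(x,T)$ finds no live point in $N[x]$ with probability at least $\rho$.*

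*Proof.* Each point found ends a chain with decreasing times, in which every point lies in the closed neighbourhood or the part of its predecessor. The total rate on those nodes is at most $2B/\eta$. So the expected number of chains of length $j$ is at most $(2BT/\eta)^j/j!$. Summing and applying Markov's inequality gives the first assertion. It also shows that the recursion ends almost surely.

Suppose that each part query $(P',s)$ called by a node query $(x,t)$ independently answers no with probability $\mu_{P'}(s)$. Mark the remaining points of that node query's copy in the same way. The live points then form a Poisson process of rate $1/D$. Hence $(x,t)$ would be accepted with probability $a(x,t)$, and $N[x]$ has no live point with probability at least $e^{-BT}$.

If this holds for all the node queries called by $(P,t)$, then that query answers no with probability
$$\exp\Big(-\int_0^{\min\{t,t_P\}}\frac{g_P'(s)}{1-g_P(s)}\,ds\Big)=\mu_P(t).$$
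By induction, the last two assertions therefore hold if all part queries beyond a fixed depth are answered by independent coins with these probabilities. Letting that depth tend to infinity proves the claim. ∎

Return to the real process. A *run* is a query together with its descendants, abandoned as soon as it has found $N_0+1$ points, counted with repetition. A part $P$ is *good* if the run from $(P,T)$ finishes and answers yes. A node $x$ is *good* if the run from $(x,T)$ finishes and finds no live point in $N[x]$.

Call a part or component *used* if it has been the subject of a query or contains a point already found.

**Claim 2.** *Condition on everything revealed in at most $L$ runs. An unused part is good with probability at least $1-2\eta-o(1)$. A node in an unused component is good with probability at least $\rho-\eta-o(1)$.*

*Proof.* We couple the new run with an ideal run, updating the used parts and components as each point is found. The ideal run *clashes* if a part query finds a point in a used component, or a node query finds a new point in a used part.

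Until there is a clash, each query has a new subject. The only previously found point in that subject is the one that triggered the query, if any, and the query scans strictly earlier times. So wherever its region has been scanned by another query, the real process is known to be empty. This overlap lies in used components for a part query, and in used parts for a node query.

On the rest of the region the real process is still Poisson, and we let the ideal copy agree with it there. An ideal point in the overlap would be a clash. Thus the two runs agree unless the ideal one clashes.

There are $O(L)$ used parts and components, and a part meets a component in at most two nodes. Each node carries $O(1/D)$ points in expectation. So a single scan clashes with something used before that scan with probability $O(L/D)$. It finds two points in both the same part and the same component with probability $O(1/D)$. A run makes $O(1)$ scans, so it clashes with probability $o(1)$. Now apply Claim 1. ∎

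We exclude two kinds of bad event:

- for a node $x$, more than $6\eta BD$ of its neighbours lie in parts that are not good;
- for a part $P$, fewer than $\rho|P|/3$ of its nodes are good.

For the first, let $X$ be the set of neighbours of $x$ that lie in parts. We may assume $|X|>6\eta BD$. Let $\varphi$ be the proportion of $X$ in parts that are not good. Choose $L$ independent uniform nodes of $X$ and test their parts in turn. Each is in a used part with probability $O(L/D)$, so Claim 2 gives $\mathbb E\varphi^L\le(3\eta)^L$. Hence $\mathbb P[\varphi>6\eta]\le2^{-L}$.

For the second, test $L$ independent uniform nodes of $P$. As $|P|\ge D/T$, each is in a used component with probability $O(L/D)$. The same argument bounds the probability of the bad event by $\big((1-2\rho/3)/(1-\rho/3)\big)^L$.

Make every part a clique in $H^+$. The resulting graph has maximum degree $O(D)$, and each bad event depends only on proposals within bounded distance in it. So each is mutually independent of all but $D^{O(1)}$ others. By the local lemma there is an outcome with no bad event.

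For each served part, take the node that served it. These nodes are independent, and none is adjacent to a good node. Every unserved part has at least $\rho D/(3T)\ge12\eta BD$ good nodes. An unserved part is not good, so every node has at most $6\eta BD$ neighbours in unserved parts. Theorem 1.10(a), applied to the good nodes of the unserved parts, completes the transversal. ∎

### 2.3 Proof of Theorem 1.3

We may assume $\iota\le1$. Let $D=\Delta+1$, and give each vertex a list of $\lfloor(2/(2+\sigma)+\iota)\Delta\rfloor$ colours. Let $F=H$ have a node $(v,c)$ for each colour $c$ in the list of $v$, and join $(u,c)$ to $(v,c)$ when $uv\in E(G)$. The nodes with first coordinate $v$ form a part, which meets each component at most once.

For a node $x$, take $n$ and $M$ as in Lemma 2.2, and put $\alpha=n/D$ and $\tau=(n^2-M)/D^2$. Then $\tau\le\alpha^2$, and sparsity gives $\tau\le1-\sigma+3/D$. Therefore
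$$\frac1{\beta(x)}\ge\frac1\alpha+\frac12-\frac\tau{2\alpha^2}=\frac{3-\tau}2+\frac{1-\alpha}\alpha\Big(1-\frac{\tau(1+\alpha)}{2\alpha}\Big)\ge\frac{3-\tau}2 .$$
Theorem 2.1 now applies with $b_x=2/(2+\sigma)+o(1)$, with $y_x=0$, and with $\iota/2$ in place of $\iota$. The transversal is the required colouring. ∎

## 3 Colouring with at least $0.99\Delta$ colours

Theorem 2.1 needs some slack, and a $k$-clique has none. Following Reed [22], we separate dense clusters from the sparse remainder and merge nonadjacent pairs within clusters.

We then colour the clusters only up to a binary choice. Each is divided into *switches*, which receive two colours that may be used in either order. A sparse vertex can usually have a neighbouring switch set in its favour, so a neighbour in a cluster costs it much less than a whole colour. Independently permutable pieces of a colouring also appear, for a different purpose, in [20].

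Throughout this section $k$ is large, and
$$D=\lfloor k/0.99\rfloor+1,\qquad r=D-k=(0.01+o(1))D,\qquad d=0.044D .$$
Let $G$ be a counterexample to Theorem 1.5 with the fewest vertices. Its closed neighbourhoods have size at most $D$, and its proper induced subgraphs are $k$-colourable.

### 3.1 Properties of a minimal counterexample

The first lemma is a case of a result of Kelly and Postle [17, Theorem 4.1]. We include the short proof.

**Lemma 3.1.** *If a set $X$ of $n$ vertices contains an antimatching of size $\nu$, then it contains at least $\nu(n-\nu)-rn$ nonadjacent pairs.*

*Proof.* Take a smallest counterexample $X$, and let $s_u=|X\setminus N[u]|$. Delete in turn an unmatched vertex $u$, a matched vertex $a$, or a matched pair $a,b$. Minimality gives
$$s_u<\nu-r,\qquad s_a<n-\nu-r,\qquad s_a+s_b<n-2r .$$
Colour $G-X$ with $k$ colours. Each $u\in X$ has at least $n-s_u-r$ available colours. So unmatched vertices have at least $n-\nu$, matched vertices have at least $\nu$, and the two list sizes in a matched pair sum to at least $n$.

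While some matched pair has a common available colour, use it on that pair and delete it from all lists. The three bounds persist with $n-2$ and $\nu-1$ in place of $n$ and $\nu$.

When this stops, Hall's condition holds. A set containing a whole pair sees at least $n$ colours. Any other set has at most $n-\nu$ vertices, and at most $\nu$ if all of them are matched. Thus $G$ is $k$-colourable, a contradiction. ∎

The next lemma shows that a vertex sees either little or almost all of a large clique. Statements of this kind are familiar from work on the Borodin–Kostochka conjecture; compare [26, Lemma 2.1].

**Lemma 3.2.** *Let $K$ be a clique with $|K|\ge D-d$. Every $w\notin K$ has fewer than $d+r$ neighbours in $K$ or fewer than $r$ nonneighbours in $K$.*

*Proof.* For any vertex $u$, every $k$-colouring of $G-u$ uses all colours on $N(u)$, and so repeats at most $r-1$ colours there.

Suppose that $w$ violates the lemma, and colour $G-w$. Let $Q=K\setminus N(w)$. Let $P$ consist of the vertices of $K\cap N(w)$ whose colour occurs only once on $N(w)$. Then $|Q|\ge r$ and $|P|>d$. For $u$ in one of these sets and $u'$ in the other, draw an arc $u\to u'$ if no neighbour of $u$ outside $K\cup\{w\}$ has the colour of $u'$.

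A vertex of $Q$ has at most $d$ neighbours outside $K$, so it has an outgoing arc. For $u\in P$, moving its colour to $w$ gives a colouring of $G-u$. Some vertex of $Q$ then has a colour that is not repeated on $N(u)$, so $u$ also has an outgoing arc.

Take a directed cycle and give each of its vertices the colour of its successor. The colouring of $G-w$ stays proper, and some colour has moved from $P$ to $Q$. That colour is now available at $w$, a contradiction. ∎

The last lemma of this subsection applies to arbitrary graphs.

**Lemma 3.3.** *Suppose that $J$ has at most $(3k-1)/2$ vertices and $\chi_2(J)>k$. Then some set $Y$ with $\chi_2(J[Y])>k$ contains two vertices that are each adjacent to all other vertices of $Y$.*

*Proof.* By the Tutte–Berge formula, there is a set $Y$ with $\chi_2(J)=(|Y|+q)/2$, where $q$ counts the odd components of the complement of $J[Y]$. Each odd component forces a colour class of size one, so $\chi_2(J[Y])\ge(|Y|+q)/2>k$. If at most one component were a single vertex, then $q\le(|Y|+2)/3$. This would give $(|Y|+q)/2\le(2|Y|+1)/3\le k$. ∎

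### 3.2 Clusters and sparse vertices

Choose a maximal family of disjoint cliques of size at least $D-d=0.956D$. For each such clique $K$, its *cluster* consists of $K$ and all vertices with fewer than $r$ nonneighbours in $K$. We call $K$ the *core* of the cluster. Let $S$ be the set of vertices in no cluster.

**Lemma 3.4.** *The clusters are disjoint, and a cluster $Z$ with core $K$ has the following properties.*

*(a) A vertex of $K$ has at most $d$ neighbours outside $Z$, and any other vertex of $Z$ has at most $d+r$.*

*(b) We have $|Z\setminus K|\le0.045D$, and each vertex of $S$ has at most $0.1D$ neighbours in $Z$.*

*(c) We have $\chi_2(G[Z])\le k$.*

*Proof.* The closed neighbourhood of a vertex of $Z$ contains at least $|K|-r>D/2$ vertices of $K$, and all of $K$ if the vertex is in the core. This gives disjointness and (a).

Counting the edges that leave $K$ gives $|Z\setminus K|\le d|K|/(|K|-r)\le0.045D$. By Lemma 3.2, a vertex of $S$ has at most $d+r+0.045D\le0.1D$ neighbours in $Z$.

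Finally, $|Z|\le1.045D$. If (c) failed, Lemma 3.3 would give a subset of a closed neighbourhood with $\chi_2>k$, contrary to hypothesis. ∎

For $v\in S$, put $A_v=1-|N[v]\cap S|/D$. Thus $v$ has at most $A_vD$ neighbours in clusters. Define
$$b_v=\begin{cases}0.9899-0.56A_v&\text{if }A_v<0.04,\\ \max\{1-A_v,\,1/4\}&\text{otherwise.}\end{cases}$$

**Lemma 3.5.** *With $\beta$ computed in $G[S]$, every $v\in S$ satisfies $\beta(v)\le b_v$.*

*Proof.* Write $A=A_v$ and $\alpha=1-A$. Let $N[v]\cap S$ contain $\lambda D^2$ unordered nonadjacent pairs. Lemma 2.2 gives $\beta(v)\le\alpha^2/(\alpha+\lambda)\le\alpha$, which settles the case $A\ge0.04$.

Suppose that $A<0.04$ and $\beta(v)>b_v$. Then
$$0\le\frac\lambda\alpha<\frac{\alpha-b_v}{b_v}=\frac{0.0101-0.44A}{b_v}.$$
It follows that $A<0.023$, that $\alpha$ and $b_v$ exceed $0.977$, and that $\lambda/\alpha\le0.01034-0.45A$.

Let $\nu D$ be the size of a largest antimatching in $N[v]\cap S$. By Lemma 3.1,
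$$\nu(1-\nu/\alpha)\le r/D+\lambda/\alpha\le0.0204-0.45A .$$
The left side increases on $[0,\alpha/2]$ and exceeds $0.0205$ at $\nu=0.021$. So $\nu<0.021$, whence $1-\nu/\alpha>0.978$ and $\nu\le0.0209-0.46A$. The unmatched vertices form a clique in $S$ of size
$$(\alpha-2\nu)D\ge(0.9582-0.08A)D>0.956D .$$
This contradicts the maximality of our family of cliques. ∎

### 3.3 Switches

By Lemma 3.4(c), we may partition each cluster into exactly $k$ independent sets of size at most two, some possibly empty. Call these sets *elements*. We say that two sets of vertices, or a vertex and a set, are adjacent if an edge of $G$ joins them.

An element is adjacent to at most $2(d+r)<k/2$ elements of other clusters. If $k$ is odd, use Theorem 1.10(a) to choose pairwise nonadjacent elements, one from each cluster. Give them colour $k$, which will not be used again. In either case, each cluster now has $2m$ uncoloured elements, where $m=\lfloor k/2\rfloor=(0.495+o(1))D$.

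By Lemma 3.4(b), we can split these into $m$ *left* and $m$ *right* elements so that every right element is contained in the core. In each cluster we shall match the left elements with the right elements, and call the matched pairs *switches*. A vertex *straddles* a switch if it is adjacent to both of its elements.

**Lemma 3.6.** *The matchings can be chosen so that every $v\in S$ straddles at most $(0.103A_v+o(1))m$ switches.*

*Proof.* Choose the matchings independently and uniformly. Suppose that $v$ is adjacent to $a_0$ left and $a_1$ right elements of some cluster. The expected number of switches it straddles there is $a_0a_1/m$. By Lemma 3.4(b), this is at most $0.025D(a_0+a_1)/m$. So the total expectation is at most $0.025A_vD^2/m\le0.103A_vm$.

Reveal, one at a time, the partners of the at most $D$ left elements adjacent to $v$. Exchanging two partners changes the count by at most $2$. By Azuma's inequality, the count exceeds its mean by more than $D^{2/3}$ with probability at most $\exp(-D^{1/3}/8)$.

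This event depends only on the clusters adjacent to $v$, so it is mutually independent of all but $O(D^3)$ others. The local lemma finishes the proof. ∎

Put $h=0.152$. By Lemma 3.4(a), the number of edges from a switch to vertices outside its cluster is at most
$$2(d+r)+d=(h+o(1))D<m/3. \tag{1}$$
Divide the colours $1,\dots,2m$ into $m$ pairs. Apply Theorem 1.10(b) to the adjacencies between switches of different clusters. It assigns a pair of colours to each switch, so that two switches receive different pairs if they are adjacent or lie in the same cluster.

A switch has two *settings*, namely the two ways to give its colours to its elements. Every choice of settings is a proper colouring of $G-S$.

### 3.4 Proof of Theorem 1.5

Let $F$ consist of $2m$ disjoint copies of $G[S]$, with nodes $(v,c)$ for $v\in S$ and $1\le c\le2m$. A colour pair $\pi$ is *blocked* at $v$ if $v$ straddles a switch assigned $\pi$. Otherwise let $j_\pi(v)$ be the number of switches assigned $\pi$ that are adjacent to $v$.

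A node $(v,c)$ with $c\in\pi$ is *usable* if $\pi$ is not blocked at $v$ and $j_\pi(v)\le10^4$. The usable nodes with first coordinate $v$ form the part $P_v$.

A usable node $(v,c)$ *forbids* a setting of a switch if that setting gives colour $c$ to a neighbour of $v$. It never forbids both settings of one switch. Form $H$ from $F$ by joining any two usable nodes that forbid opposite settings of some switch.

An independent transversal of the parts colours $G[S]$ properly and leaves an unforbidden setting for every switch. It therefore gives a $k$-colouring of $G$. So it suffices to check the hypotheses of Theorem 2.1.

Edges of $H$ stay within a colour pair, so a part meets each component at most twice. By (1), each setting is forbidden by at most $(h+o(1))D$ nodes. For a usable node $x=(v,c)$ with $c\in\pi$, we may thus take $y_x=(h+o(1))j_\pi(v)$. For other nodes we take $y_x=0$. By Lemma 3.5, we may take $b_x=b_v$.

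Fix $v$, and write $A=A_v$, $b=b_v$ and $j_\pi=j_\pi(v)$. Let $zm$ pairs be blocked at $v$. Sums over $\pi$ below run over the unblocked pairs. Lemma 3.6 and a count of the neighbours of $v$ in clusters give
$$z\le0.103A+o(1),\qquad 2z+\frac1m\sum_\pi j_\pi\le\frac{AD}m\le2.021A. \tag{2}$$
We claim that
$$\Phi:=\frac1m\sum_\pi f(b,hj_\pi)\ge\frac1{0.9899}-o(1). \tag{3}$$
Note that $f(b,y)$ is decreasing and convex in $y$.

*Case 1: $A<0.04$.* Here $b>0.9675$, so
$$\frac{f(b,h)}{f(b,0)}=\frac b{(1+h)(b+h)}>\frac{0.9675}{1.152\cdot1.1195}>\frac34 .$$
By convexity, $f(b,hj)\ge(1-j/4)/b$ for every integer $j\ge0$. Using (2),
$$b\,\Phi\ge1-z-\frac{2.021A-2z}4\ge1-0.557A-o(1).$$
Since $b\le0.9899(1-0.557A)$, this proves (3).

*Case 2: $A\ge0.04$.* Here $z\le0.11A$. By (2), the mean of $j_\pi$ over the unblocked pairs is at most $(2.021A-2z)/(1-z)\le2.03A$. As $2.03h<0.31$, Jensen's inequality gives
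$$\Phi\ge\frac{1-0.103A-o(1)}{(1+0.31A)(b+0.31A)} .$$
If $A\le3/4$, then $b=1-A$ and the denominator is at most $1-0.38A$. So $\Phi\ge1+0.277A-o(1)>1.011$. If $A>3/4$, the denominator is at most $1.31\cdot0.56$, and $\Phi>1.2$. Both bounds imply (3).

A pair with $j_\pi>10^4$ has $f(b,hj_\pi)<10^{-6}$. Therefore
$$\sum_{x\in P_v}f(b_x,y_x)\ge2m\Big(\frac1{0.9899}-10^{-6}-o(1)\Big)\ge1.00009D .$$
Theorem 2.1 applies with $C=10^4$ and $\iota=0.00009$. Hence $G$ is $k$-colourable, a contradiction. ∎

## 4 Three applications and one adaptation

### 4.1 Proof of Theorem 1.2

By the choice of $q$, we have $q\le\Delta$ and
$$(q-1)(q-2)\le(1-\sigma)\Delta(\Delta-1)<q(q-1).$$
It follows that $\sqrt{1-\sigma}\,\Delta<q<\sqrt{1-\sigma}\,\Delta+2$. In particular, $q\ge0.99\Delta$. The disjoint union of $K_q$ and $K_{1,\Delta}$ is $\sigma$-sparse, has maximum degree $\Delta$, and needs $q$ colours.

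Conversely, let $G$ be $\sigma$-sparse with maximum degree $\Delta$, and suppose that $\chi(G)>q$. By Theorem 1.5, some vertex $v$ has $\chi_2(G[N[v]])>q$. Let $n=|N(v)|$, and let $\nu$ be the size of a largest antimatching in $N(v)$. Then $n-\nu\ge q$, so $n\ge0.99\Delta$ and $\nu\le0.01\Delta$. Theorem 1.11, applied to the complement of $G[N(v)]$, shows that $N(v)$ spans at least
$$\binom{n-\nu}2\ge\binom q2>(1-\sigma)\binom\Delta2$$
edges. This is a contradiction. ∎

### 4.2 Proof of Theorem 1.7

Suppose that a closed neighbourhood has $n$ vertices and a largest antimatching of size $\nu$. Then $n-2\nu\le\omega$, so its value of $\chi_2$ is $n-\nu\le(\Delta+1+\omega)/2$. Apply Theorem 1.5. ∎

### 4.3 Proof of Theorem 1.9

For (a), we may take $\Lambda$ to be an integer. Let $k$ be the stated bound, and suppose that $\chi(G)>k$. Theorem 1.5 and Lemma 3.3 give a set $Y$ of more than $k$ vertices, two of which are each adjacent to all the others. These two have at least $k-1>\Lambda$ common neighbours, a contradiction.

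For (b), form $F$ and its parts as in Subsection 2.3, with $D=\Delta+1$. Enlarge $F$ by pendant nodes, belonging to no part, until every original node $x$ has $|N_F[x]|=D$. In the notation of Lemma 2.2, every $u\in N_F(x)$ then has $s\le s_u\le D$, where $s=\hat\sigma\Delta-1$.

For $p,p'\in[s,D]$ we have
$$(D+p+p')\Big(\frac1p+\frac1{p'}\Big)\le\frac{2(D+2s)}s .$$
Indeed, the left side is convex in each variable, and the inequality holds at the four corners. Consequently,
$$\sum_{(u,w)}\frac1{D+s_u+s_w}\ge\frac s{2(D+2s)}\sum_{(u,w)}\Big(\frac1{s_u}+\frac1{s_w}\Big)=\frac{s(D-1)}{D+2s}.$$
Lemma 2.2 gives $\beta(x)\le1-\hat\sigma/(1+2\hat\sigma)+o(1)$. Theorem 2.1 with $H=F$ completes the proof. ∎

## 5 Conclusion

For large $\Delta$, cliques are extremal among $\sigma$-sparse graphs when $\sigma\le0.0199$, and they are not when $\sigma=0.994$. We have not determined where the change occurs. Beyond the range of Theorem 1.2, the optimal coefficient lies between $\sqrt{1-\sigma}$ and $2/(2+\sigma)$, which differ by $O(\sigma^2)$.

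The constant $0.99$ is limited mainly by the degree bound (1). In Theorem 1.5 it cannot be lowered below $5/6$. Indeed, the blow-up of a $5$-cycle by copies of $K_m$ has $\Delta=3m-1$ and $\chi\ge5m/2$, while every closed neighbourhood has $\chi_2=2m$. It would be interesting to know whether every constant above $5/6$ works.

Finally, the switches rely on one pairing of the colours across the whole graph. We leave open whether Theorems 1.2 and 1.5 hold for list colouring.

## References

[1] N. Alon, M. Krivelevich and B. Sudakov, Coloring graphs with sparse neighborhoods, *J. Combin. Theory Ser. B* 77 (1999).

[2] B. Bollobás, The independence ratio of regular graphs, *Proc. Amer. Math. Soc.* 83 (1981).

[3] M. Bonamy, T. Perrett and L. Postle, Colouring graphs with sparse neighbourhoods: bounds and applications, *J. Combin. Theory Ser. B* 155 (2022).

[4] P. Bradshaw, A. Dhawan, A. Methuku and M. C. Wigal, Toward Vu's conjecture, arXiv:2508.16818.

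[5] H. Bruhn and F. Joos, A stronger bound for the strong chromatic index, *Combin. Probab. Comput.* 27 (2018).

[6] D. de Caen, An upper bound on the sum of squares of degrees in a graph, *Discrete Math.* 185 (1998).

[7] J. Cheng and R. Wang, The Erdős–Nešetřil conjecture for graphs of large maximum degree, arXiv:2612.29989.

[8] L. Cook, R. J. Kang, E. Robinson and G. Zwaneveld, Vu's conjecture holds for claw-free graphs, arXiv:2510.15553.

[9] E. Davey, E. Hurley, R. de Joannis de Verclos, R. J. Kang and J. Volec, Strong edge-colouring via local flag algebras, arXiv:2607.17421.

[10] E. Davies, R. J. Kang, F. Pirot and J.-S. Sereni, Graph structure via local occupancy, arXiv:2003.14361.

[11] P. Erdős and T. Gallai, On maximal paths and circuits of graphs, *Acta Math. Acad. Sci. Hungar.* 10 (1959).

[12] P. E. Haxell, A note on vertex list colouring, *Combin. Probab. Comput.* 10 (2001).

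[13] P. E. Haxell, On the strong chromatic number, *Combin. Probab. Comput.* 13 (2004).

[14] E. Hurley, R. de Joannis de Verclos and R. J. Kang, An improved procedure for colouring graphs of bounded local density, *Adv. Comb.* 2022:7.

[15] A. Johansson, Asymptotic choice number for triangle free graphs, DIMACS technical report (1996).

[16] T. Kelly, D. Kühn and D. Osthus, A special case of Vu's conjecture: coloring nearly disjoint graphs of bounded maximum degree, arXiv:2109.11438.

[17] T. Kelly and L. Postle, A local epsilon version of Reed's conjecture, *J. Combin. Theory Ser. B* 141 (2020).

[18] M. Molloy and B. Reed, A bound on the strong chromatic index of a graph, *J. Combin. Theory Ser. B* 69 (1997).

[19] M. Molloy and B. Reed, Colouring graphs when the number of colours is almost the maximum degree, *J. Combin. Theory Ser. B* 109 (2014).

[20] T. Murff and X. D. Arsiwalla, Palette orders, a local Reed-type inequality, and the Berge–Füredi bound, arXiv:2612.39835.

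[21] H. N. Nguyen and K. Onak, Constant-time approximation algorithms via local improvements, *Proc. FOCS* (2008).

[22] B. Reed, $\omega$, $\Delta$, and $\chi$, *J. Graph Theory* 27 (1998).

[23] V. Rödl and L. Thoma, Asymptotic packing and the random greedy algorithm, *Random Structures Algorithms* 8 (1996).

[24] J. Spencer, Asymptotic packing via a branching process, *Random Structures Algorithms* 7 (1995).

[25] V. H. Vu, A general upper bound on the list chromatic number of locally sparse graphs, *Combin. Probab. Comput.* 11 (2002).

[26] H. Wang, A proof of the Borodin–Kostochka conjecture, arXiv:2612.33470.
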